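# The phonon-assisted transport problem: quantum diffusion for disordered systems at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a central limit theorem, with a strictly positive diffusion matrix, for a lattice particle in a bounded ergodic potential coupled to an array of thermal Bose fields. The dynamics is Hamiltonian, and the dimension, the disorder, the non-zero coupling and the positive temperature are arbitrary.

**Contents**

1. Introduction
2. Basic dynamics
3. Cook's formula and the space of stationary states
4. Proof outline for Proposition 1.2 and forward/backward waves
5. Proof of Lemma 4.1
6. Proof of Lemma 4.2

## 1 Introduction

This paper concerns the long-time motion of a quantum particle in a disordered solid at positive temperature. The particle and the vibrations of the solid evolve together by

$$i\partial_t\psi(t)=H\psi(t),\qquad H=H_0+V(X)+H_f+\phi_X(g),\qquad \psi(0)\in\mathcal H=\ell^2(\mathbb Z^d)\otimes\mathcal F. \tag{1.1}$$

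The notation is as follows.

- $X\in\mathbb Z^d$ is the position of the particle, and $(H_0\varphi)(x)=\sum_z h(z)\varphi(x+z)$ is its hopping.
- $V$ is a static random potential.
- $\mathcal F$ is the bosonic Fock space over $\ell^2(\mathbb Z^d)\otimes L^2(\mathbb R,d\omega)$, with vacuum $\Omega$, number operator $N$ and free generator $H_f=d\Gamma(\omega)$. Both signs of $\omega$ occur because we use the thermal representation, in which $\Omega$ is the Gibbs state of the free fields.
- $a_x(f)=a(\delta_x\otimes f)$ and $\phi_x(f)=a_x(f)+a_x(f)^*$. Each site has its own field, and the particle couples to the field at the site it occupies.

Two cases are of particular interest.

1. For $V=0$, (1.1) is the model of quantum Brownian motion of De Roeck, Fröhlich and Pizzo [DFP].
2. For independent $V(x)$, it is the Anderson model coupled to phonons. Without the fields the particle may be localized. The fields are expected to restore conduction by phonon-assisted hopping [MA].

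For Hamiltonian reservoirs, diffusion at infinite time has been proved by perturbation theory and without disorder. The case $V=0$ is treated in [DFP] for small coupling and exponentially decaying field correlations, and [DFS] adds a weak external force for a heavy particle. A heavy particle with an internal degree of freedom, weakly coupled to one propagating field, is treated in [DF] for $d\ge4$ and in [DK] for $d\ge3$.

With static disorder, diffusion is known when the reservoir is replaced by a model without memory. Schenker [S], extending [KS], uses a Markovian random potential, and Fröhlich and Schenker [FS] use a Lindblad term. To our knowledge, diffusion for (1.1) has been open both at large coupling with $V=0$ and at any coupling with disorder. We settle both cases.

The main idea comes from the work of Soffer and Wu [SW] on three quasi-particles. Following Enss [E], they split a state into forward and backward waves, and compare the first with the distant future and the second with the past. In the resulting Duhamel integrals they estimate only the free flow, and bound the interacting propagator by unitarity. They conclude, with no Mourre estimate for the full Hamiltonian, that a state with no outgoing channel is bound.

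We apply this scheme to the field quanta. It shows that a state which does not radiate is in equilibrium, and it needs no small parameter. We combine it with a Lax–Phillips semigroup [LP], a separation of slow and fast modes as in [S], and the corrector method [PV, KV].

### 1.1 Problems

We ask whether $X/\sqrt t$ has a Gaussian limit for every initial state, and whether its covariance is finite and non-degenerate. All parameters are fixed before $t\to\infty$. Non-degeneracy means that the fields destroy localization and produce normal transport.

### 1.2 Preliminaries, assumptions and results

Fix $d\ge1$ and $0<\beta<\infty$.

**Assumption 1.1.** The function $h$ is real and even, and $h(0)=0$. Its support $\Sigma$ is finite and generates $\mathbb Z^d$.

**Assumption 1.2.** $V_\alpha(x)=v(\sigma_x\alpha)$, where $\sigma$ is an ergodic measure-preserving action of $\mathbb Z^d$ on a probability space $(\Xi,\mathbb P)$, and $v$ is real, measurable and bounded.

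**Assumption 1.3.** The function $g$ is real and Schwartz, $g(\omega)\ne0$ for $\omega\neq0$, and $g(-\omega)^2=e^{-\beta\omega}g(\omega)^2$.

The last identity is the KMS condition. It implies that $\tilde g:=e^{-\beta\omega/2}g=\pm g(-\,\cdot)$ is Schwartz. The Ohmic and super-Ohmic spectral densities $\gamma\omega^{2n+1}e^{-\omega^2}$, with any $\gamma>0$, correspond to

$$g(\omega)=\omega^n\Big(\frac{\gamma\,\omega e^{-\omega^2}}{1-e^{-\beta\omega}}\Big)^{1/2},\qquad n=0,1,2,\dots$$

Let $\mathcal R$ be the von Neumann algebra generated by all $e^{i\phi_x(f)}$ with $f$ in the real span of $\{e^{it\omega}g\}_{t\in\mathbb R}$. This is the Araki–Woods algebra in the form used in [AW, JP]. The vector $\Omega$ is cyclic and separating for $\mathcal R$. Its modular operator is $e^{-\beta H_f}$, and its modular conjugation $J_0$ maps $\phi_x(g)$ to $\phi_x(\tilde g)$.

The observables form $\mathcal M=B(\ell^2)\otimes\mathcal R$, which is preserved by $\tau^t(B)=e^{itH}Be^{-itH}$. Every normal state is a mixture of vector states in $\mathcal H$. Equilibrium, with the particle near $y$, is described by

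$$\Omega_y:=e^{-\beta H/2}(\delta_y\otimes\Omega).$$

**Proposition 1.1.** For every bounded $V$, the vectors $\Omega_y$ exist, and $\{B'\Omega_y: B'\in\mathcal R',\ y\in\mathbb Z^d\}$ is total in $\mathcal H$.

This is proved in Sections 2 and 3. The next proposition is proved in Sections 4–6.

**Proposition 1.2.** There is a complex quadratic form $\mathsf D$ on $\mathbb R^d$, with $\operatorname{Re}\mathsf D(k)>0$ for $k\ne0$, such that as $t\to\infty$:

(a) $\langle\varphi,\tau^{-t}(e^{ik\cdot X/\sqrt t})\Omega_0\rangle\to e^{-\mathsf D(k)}\langle\varphi,\Omega_0\rangle$ in $L^2(\Xi)$, for every $\varphi\in\mathcal H$;

(b) $t^{-1}\,\mathbb E\|k\cdot Xe^{itH}\Omega_0\|^2\to2\operatorname{Re}\mathsf D(k)\,\mathbb E\|\Omega_0\|^2$.

Our main result follows from these two propositions.

**Theorem 1.1.** Under Assumptions 1.1–1.3 there is a non-random, real, positive definite matrix $D$ with the following properties. For every unit vector $\psi(0)\in\mathcal H$ and every $k\in\mathbb R^d$,

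$$\lim_{t\to\infty}\langle\psi(t),e^{ik\cdot X/\sqrt t}\,\psi(t)\rangle=e^{-k\cdot Dk}\quad\text{in $\mathbb P$-probability}. \tag{1.2}$$

Moreover,

$$\lim_{t\to\infty}\frac{\mathbb E\|k\cdot Xe^{-itH}\Omega_0\|^2}{2t\,\mathbb E\|\Omega_0\|^2}=k\cdot Dk. \tag{1.3}$$

*Proof.* Put $B_t=\tau^{-t}(e^{ik\cdot X/\sqrt t})$. By translation covariance, Proposition 1.2(a) holds with any $\Omega_y$ in place of $\Omega_0$. Hence every sequence of times tending to infinity has a subsequence along which, almost surely, $B_t\Omega_y\to e^{-\mathsf D(k)}\Omega_y$ weakly for all $y$.

The unitaries $B_t$ commute with $\mathcal R'$. By Proposition 1.1, $B_t\to e^{-\mathsf D(k)}$ weakly along this subsequence. Replacing $k$ by $-k$ takes adjoints and leaves $\mathsf D$ unchanged. So $e^{-\mathsf D(k)}$ is real for every $k$, and $\mathsf D(k)=k\cdot Dk$ with $D$ real and positive definite.

Complex conjugation in the variables $(x,\omega)$ commutes with $H$ and fixes $\Omega_0$. It reverses time, and gives (1.2) and (1.3). ∎

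**Remark.** Our class of couplings differs from that of [DFP]: we need no analyticity, but we require $g\neq0$ away from $\omega=0$. The proof gives no explicit lower bound on $D$. It does not cover zero temperature or the single propagating field of [DF, DK].

## 2 Basic dynamics

We use the variable $r$ conjugate to $\omega$, chosen so that $f^t:=e^{it\omega}f$ is $f(r+t)$. Free quanta then move to the right with unit speed. For an operator $b$ on $L^2(\mathbb R)$ we write $d\Gamma(b)$ and $\Gamma(b)$ for $d\Gamma(1\otimes b)$ and $\Gamma(1\otimes b)$. We set $N_m=d\Gamma(\langle r\rangle^m)$.

In Sections 2.1 and 2.2, $V$ is any bounded potential, and constants depend on it only through $\|V\|_\infty$.

### 2.1 The doubled space

Let $\widehat{\mathcal H}=\ell^2(\mathbb Z^d;\mathcal H)$. The new index $y$ is the position of a mirror particle, and $Y$ is multiplication by $y$. Let $P_x$ and $Q_x$ project onto $X=x$ and $Y=x$. The algebra $\mathcal M$ acts componentwise, with commutant $\mathcal M'=B(\ell^2_Y)\otimes\mathcal R'$. Let $J$ be the antiunitary that exchanges $X$ and $Y$ and acts as $J_0$ on $\mathcal F$. Then $J\mathcal MJ=\mathcal M'$.

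The Liouvillean and its group are

$$(\mathcal L\psi)(y)=\big(H-V(y)-\phi_y(\tilde g)\big)\psi(y)-\sum_zh(z)\psi(y+z),\qquad U(t)=e^{-it\mathcal L}.$$

Without hopping, $U(t)$ acts at fixed $(X,Y)$ as $e^{-itH_f}$ times a Weyl operator and a phase. The hopping is a bounded perturbation. This defines $\mathcal L$ as a self-adjoint operator with core $D(H_f)\cap D(N^{1/2})$. The same construction works for any pair of couplings in $L^2$.

In the interaction picture with respect to $H_f$, the group factors into a unitary in $\mathcal M$ and a unitary in $\mathcal M'$. Hence

$$U(-t)BU(t)=\tau^t(B),\qquad B\in\mathcal M. \tag{2.1}$$

All iterated commutators of $\mathcal L$ with $X$ and $Y$ are bounded. Therefore, for any couplings,

$$\|\langle Y\rangle^\ell U(t)\langle Y\rangle^{-\ell}\|\le C_\ell\langle t\rangle^{|\ell|},\qquad \big\||Y-x|\,U(t)Q_x\big\|\le C|t|, \tag{2.2}$$

and the same holds with $X$ and $P_x$. Thus $U(t)$ acts on $\widehat{\mathcal H}^\ell:=\langle Y\rangle^{-\ell}\widehat{\mathcal H}$ for all $\ell\in\mathbb R$.

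By the Dyson series and (2.2), $U(t)$ converges strongly on each $\widehat{\mathcal H}^\ell$ in the following situations: the potentials converge pointwise and boundedly, the couplings converge in $L^2$, or the hopping is restricted to growing cubes.

### 2.2 The equilibrium vector

**Lemma 2.1.** (a) The vectors $\Omega_y$ exist, are real, and depend continuously on $V$ under bounded pointwise convergence. For every $m$,

$$\|\Omega_y\|\ge c,\qquad\|\langle X-y\rangle^m(N_m+1)^{1/2}\Omega_y\|\le C_m.$$

(b) The sequence $\widehat\Omega=(\Omega_y)_y\in\widehat{\mathcal H}^{-d}$ satisfies $U(t)\widehat\Omega=\widehat\Omega$.

(c) Let $B=P_xBP_{x'}\in\mathcal M$, $\theta\in C_c^\infty(\mathbb R)$ and $\theta_\beta(\omega)=e^{-\beta\omega/2}\theta(\omega)$. Then

$$JB\widehat\Omega=(JBJ)\widehat\Omega,\qquad \theta(\mathcal L)JB^*\widehat\Omega=\theta_\beta(\mathcal L)B\widehat\Omega. \tag{2.3}$$

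*Proof.* Expand in powers of $H_0$. Consider paths $\gamma:[0,\beta/2]\to\mathbb Z^d$ ending at $y$. Give a path with jumps $z_1,\dots,z_n$ at times $s_1<\dots<s_n$ the weight $d\gamma=\prod_i(-h(z_i))\,ds_i$. Then

$$\Omega_y=\int d\gamma\;e^{c(\gamma)}\,\delta_{\gamma(0)}\otimes e^{a^*(z_\gamma)}\Omega,\qquad z_\gamma=-\int_0^{\beta/2}\delta_{\gamma(s)}\otimes e^{-s\omega}g\,ds,$$

where

$$c(\gamma)=-\int V(\gamma(s))\,ds+\iint_{s<s'}\delta_{\gamma(s),\gamma(s')}\langle g,e^{-(s'-s)\omega}g\rangle\,ds\,ds'.$$

To justify the formula, replace $\beta/2$ by $\zeta$ with $0\le\operatorname{Re}\zeta\le\beta/2$. Since $\|e^{-\zeta\omega}g\|\le\|g\|$, the series is continuous in this strip and analytic inside it. On the imaginary axis it is the Dyson series of $e^{-\zeta H}(\delta_y\otimes\Omega)$. The formula follows by analytic continuation.

The functions $e^{-s\omega}g$, $0\le s\le\beta/2$, are real and bounded in Schwartz space, because $g$ and $\tilde g$ are Schwartz. Paths with $n$ jumps have total weight at most $C^n/n!$. This gives the upper bounds, the reality and the continuity. Jensen's inequality gives $\|\Omega_y\|\ge e^{-\beta V(y)/2}$.

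For (b) and (c) we use the following theorem [DJP, §§3 and 5]. Let $\Omega^0$ be cyclic and separating for a von Neumann algebra, with modular operator $e^{-\beta L^0}$ and conjugation $J$. Let $W$ be self-adjoint and affiliated with the algebra, with $\Omega^0\in D(e^{-\beta W/2})$. Suppose that $L^0+W$ and $L^0+W-JWJ$ are essentially self-adjoint on the intersections of the domains. Then $e^{-\beta(L^0+W)/2}\Omega^0$ is cyclic and separating, with conjugation $J$ and modular operator $e^{-\beta(L^0+W-JWJ)}$.

Confine both particles to a finite cube, and take

$$\Omega^0=\sum_y\delta_y\otimes\delta_y\otimes\Omega,\qquad L^0=H_f,\qquad W=H_0+V(X)+\phi_X(g).$$

Here $W$ is a matrix depending affinely on finitely many commuting Gaussian variables, so $\Omega^0\in D(e^{-\beta W/2})$. The theorem gives (b) and (c) in the cube. There the equilibrium vector is given by the same series with confined paths. Both statements therefore pass to the limit of growing cubes. ∎

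### 2.3 The fiber Hilbert space

Let $T_y$ translate the particle and the fields, so that $T_yH_{\sigma_y\alpha}T_y^*=H_\alpha$. Put $\mathcal K=L^2(\Xi;\mathcal H)$. For $u\in\mathcal K$ define

$$\hat u(\alpha,y)=T_y\,u(\sigma_y\alpha).$$

Almost surely $\hat u\in\widehat{\mathcal H}^{-d}$, and $\widehat\Omega$ is the extension of $\Omega_0$. On vectors $e^{i\kappa\cdot Y}\hat u$, the group $U(t)$ acts as $u\mapsto e^{-itL_\kappa}u$, where

$$(L_\kappa u)(\alpha)=\big(H-V(0)-\phi_0(\tilde g)\big)u(\alpha)-\sum_zh(z)e^{i\kappa\cdot z}\,\hat u(\alpha,z).$$

This operator is self-adjoint on $\mathcal K$, $\|L_\kappa-L_0\|\le C|\kappa|$, and $L_0\Omega_0=0$. Taking the component $y=0$ of $U(t)e^{i\kappa\cdot X}\widehat\Omega$ and using (2.1), we get

$$\tau^{-t}(e^{i\kappa\cdot X})\Omega_0=e^{-itL_\kappa}e^{i\kappa\cdot X}\Omega_0. \tag{2.4}$$

Write $\|\cdot\|_{\mathbb E}$ for the norm of $L^2(\Xi;\widehat{\mathcal H})$. By stationarity,

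$$\|P_x\hat u\|_{\mathbb E}=\|Q_x\hat u\|_{\mathbb E}=\|u\|,\qquad\|a_0(f)\hat u\|_{\mathbb E}^2=\sum_x\|a_x(f)u\|^2. \tag{2.5}$$

**Slow modes.** For $F\in L^2(\Xi)$ put $\iota F=F\Omega_0$. Let $\rho(\alpha)=\|\Omega_0(\alpha)\|^2$ and $\bar\rho=\mathbb E\rho$. Then $\Theta=\iota\rho^{-1}\iota^*$ is the orthogonal projection onto $\operatorname{Ran}\iota$. For vector fields $\xi\in L^2(\Xi;\mathbb C^\Sigma)$ define

$$(\nabla_\kappa F)_z=e^{i\kappa\cdot z}F\circ\sigma_z-F,\qquad j\xi=-\sum_zh(z)\xi_z\Omega_z,\qquad(\mathsf c\xi)_z=h(z)\langle\Omega_0,\Omega_z\rangle\xi_z.$$

Write $\nabla=\nabla_0$, and let $\mathbf k$ be the constant field $\mathbf k_z=k\cdot z$. From $L_0\Omega_0=0$ and the reality of $\langle\Omega_0,\Omega_z\rangle$ we obtain

$$L_\kappa\iota=j\nabla_\kappa,\qquad\iota^*j\xi=\tfrac12\nabla_\kappa^*\mathsf c\,\xi\quad\text{whenever } e^{i\kappa\cdot z}\xi_{-z}\circ\sigma_z=-\xi_z. \tag{2.6}$$

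The last condition holds for $\xi=\nabla_\kappa F$, and for $\xi=\mathbf k$ when $\kappa=0$.

Let $\mathcal E_0$ be the closure of $\operatorname{Ran}\nabla$, and let $\mathcal E=\mathcal E_0+\{\mathbf k:k\in\mathbb C^d\}$. For $\xi\in\mathcal E$, the field $\xi_z(\sigma_y\alpha)$ is almost surely of the form $\Phi(y+z)-\Phi(y)$ for some function $\Phi$ on $\mathbb Z^d$.

Call a bounded map $I$ into $\mathcal K$ *local* if $N_m^{1/2}I$ is bounded for all $m$. By Lemma 2.1, $\iota$, $j$ and $\Theta$ are local.

## 3 Cook's formula and the space of stationary states

### 3.1 Cook's formula

Put $S_x(f)=\langle f,g\rangle P_x-\langle f,\tilde g\rangle Q_x$.

**Lemma 3.1.** For any couplings in $L^2$ and any $t\in\mathbb R$,

$$a_x(f)U(t)=U(t)a_x(f^t)-i\int_0^tU(s)S_x(f^s)U(t-s)\,ds \tag{3.1}$$

on the domain of $a_x(f^t)$ in each $\widehat{\mathcal H}^\ell$.

*Proof.* Without hopping this is the Weyl relation. The hopping terms are bounded and commute with $a_x(f)$, so the Dyson series preserves the identity. ∎

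The integral involves only the free overlaps $\langle f^s,g\rangle$ and $\langle f^s,\tilde g\rangle$. For Schwartz $f$ these decay rapidly, however the particle moves.

Summing over an orthonormal basis, and using (2.5) and Minkowski's inequality, gives

$$\|N^{1/2}e^{-itL_\kappa}u\|\le\|N^{1/2}u\|+C|t|\,\|u\|. \tag{3.2}$$

For $f\in C_c^\infty(\mathbb R_\omega\setminus\{0\})$ define

$$A_x(f)=\int_{\mathbb R}\langle f^s,g\rangle\,U(s)P_xU(-s)\,ds,\qquad A'_x(f)=\int_{\mathbb R}\langle f^s,\tilde g\rangle\,U(s)Q_xU(-s)\,ds. \tag{3.3}$$

By (2.1), $A_x(f)\in\mathcal M$ and $A_x'(f)\in\mathcal M'$. By (2.2), $A_x(f)$ stays bounded after multiplication on either side by powers of $\langle X\rangle$. The same holds for $A_x'(f)$ and $\langle Y\rangle$.

By Assumption 1.3, $s\mapsto\langle f^s,g\rangle$ runs through all functions whose Fourier transform lies in $C_c^\infty(\mathbb R\setminus\{0\})$. In particular, the family $\{A_x(f)\}$ is closed under adjoints.

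### 3.2 Stationary states

Let $V$ be any bounded potential, and put $\dot P_x=i[H_0,P_x]$.

**Lemma 3.2.** If $B\in\mathcal M$ is $\tau$-invariant and commutes with every $A_x(f)$, then $B$ is a scalar.

*Proof.* The bounded function $s\mapsto[B,\tau^{s}(P_x)]$ has Fourier transform supported at $0$, so it is constant. Hence $[B,\dot P_x]=0$ for all $x$.

On $\ell^2$, the operator $\dot P_x$ has simple eigenvalues $\pm\|h\|_2$, with eigenvectors $e_x^\pm=\|h\|_2\delta_x\pm iH_0\delta_x$. So $B$ acts on each space $e_x^\pm\otimes\mathcal F$ by an element of $\mathcal R$. These elements agree for non-orthogonal eigenvectors. For $x\ne x'$ and signs $\epsilon,\epsilon'$,

$$\langle e_x^\epsilon,e_{x'}^{\epsilon'}\rangle=\epsilon\epsilon'(h*h)(x-x')+i(\epsilon'-\epsilon)\|h\|_2\,h(x-x').$$

If $z$ is an extreme point of the convex hull of $\Sigma$, then $(h*h)(2z)=h(z)^2\ne0$. This links $e_x^+$ to $e_x^-$ through $e_{x+2z}^+$. The imaginary term links sites that differ by an element of $\Sigma$. Thus all the elements agree, and $B=1\otimes B_0$.

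It follows that $B$ commutes with $H_0+V$. Hence $B_0$ commutes with $e^{it(H_f+\phi_x(g))}$ for each $x$. As $|x|\to\infty$, these unitaries converge weakly to a non-zero multiple of $e^{itH_f}$. So $B_0\Omega\in\ker H_f=\mathbb C\Omega$. Since $\Omega$ is separating for $\mathcal R$, the operator $B_0$ is a scalar. ∎

Fix $p=2d+1$ and $m_0=2p+2$.

**Proposition 3.1.** Suppose that $\psi$ and $N_{m_0}^{1/2}\psi$ belong to $\widehat{\mathcal H}^{-p}$, and that $U(t)\psi=\psi$ for all $t$. Then $\psi\in\mathbb C\widehat\Omega$.

*Proof.* *Step 1: $\psi$ does not radiate.* In $\widehat{\mathcal H}^{-p}$ we have

$$\|a_x(f^t)\psi\|\le\|\langle r\rangle^{-m_0/2}f^t\|\,\|N_{m_0}^{1/2}\psi\|=O(\langle t\rangle^{-p-1}).$$

By (2.2), the first term on the right of (3.1), applied to $\psi$, vanishes as $t\to\pm\infty$. Subtracting the two limits gives

$$A_x(f)\psi=A_x'(f)\psi\in\widehat{\mathcal H}. \tag{3.4}$$

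By Lemma 2.1, the same holds for $\widehat\Omega$.

*Step 2: a graph.* Let $\Psi=(\widehat\Omega,\psi)$ and $\mathcal I=\mathcal M'\langle Y\rangle^{-p}$. Let $\mathcal V$ be the closure of $\mathcal I\Psi$ in $\widehat{\mathcal H}\oplus\widehat{\mathcal H}$. It is invariant under $\mathcal M'$. For $C\in\mathcal I$,

$$U(t)C\Psi=\big(U(t)CU(-t)\big)\Psi,\qquad A_x(f)C\Psi=CA_x'(f)\Psi.$$

The operators $U(t)CU(-t)$ and $CA_x'(f)$ belong to $\mathcal I$. So $\mathcal V$ is also invariant under $U(t)$ and $A_x(f)$.

The projection onto $\mathcal V$ is therefore a $2\times2$ matrix whose entries satisfy the hypotheses of Lemma 3.2. Thus $\mathcal V=\widehat{\mathcal H}\otimes E$ for a subspace $E\subset\mathbb C^2$. Since $\widehat\Omega\neq0$, the set $\mathcal I\widehat\Omega$ is dense. If $\dim E=1$, then $\psi\in\mathbb C\widehat\Omega$.

*Step 3: $E\ne\mathbb C^2$.* Fix $A=A_x(f)$. Let $C=Q_yCQ_{y'}\in\mathcal M'$ and $B=JCJ$. Apply (2.3) to $P_{x'}A^*B$ and sum over $x'$. This gives

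$$\theta(\mathcal L)\,C^*JA\widehat\Omega=\theta_\beta(\mathcal L)\,A^*B\widehat\Omega.$$

Both $C^*JA\widehat\Omega$ and $A^*B\widehat\Omega$ lie in $\widehat{\mathcal H}^p$, so we may pair with $\psi$. By Fourier inversion and (2.2), $\theta(\mathcal L)\psi=\theta(0)\psi$, and likewise for $\theta_\beta$. Taking $\theta$ real with $\theta(0)=1$, we find

$$\langle JA\widehat\Omega,C\psi\rangle=\langle B\widehat\Omega,A\psi\rangle=\langle JA\psi,C\widehat\Omega\rangle.$$

The vectors $C\Psi$ are total in $\mathcal V$, so $(JA\psi,-JA\widehat\Omega)\perp\mathcal V$.

If $E=\mathbb C^2$, then $A\widehat\Omega=0$. Since $\mathcal I\widehat\Omega$ is dense, every $A_x(f)$ vanishes. As in Lemma 3.2, this forces $\dot P_x=0$, which is false. ∎

*Proof of Proposition 1.1.* Existence is Lemma 2.1(a). Step 2, with $\psi=0$, shows that $\mathcal I\widehat\Omega$ is dense. Taking one component gives the asserted totality. ∎

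## 4 Proof outline for Proposition 1.2 and forward/backward waves

### 4.1 Outline for Proposition 1.2

For $\lambda>0$ define

$$G_\kappa(\lambda)=(\lambda+iL_\kappa+\Theta)^{-1},\qquad\mathcal D_\kappa(\lambda)=j^*G_\kappa(\lambda)j+\tfrac i2\mathsf c.$$

The term $\Theta$ absorbs the slow modes. The operator $\mathcal D_\kappa(\lambda)$ will act as a conductivity.

**Lemma 4.1.** (a) If $I_1,I_2$ are local, then $I_1^*G_\kappa(\lambda)I_2$ converges in norm as $\lambda\downarrow0$ with $\kappa=O(\sqrt\lambda)$. The limit does not depend on the choice of $\kappa$.

(b) The limit $\mathcal D$ of $\mathcal D_\kappa(\lambda)$ satisfies $\operatorname{Re}\mathcal D\ge0$. For some $c_0>0$,

$$\operatorname{Re}\langle\xi,\mathcal D\xi\rangle\ge c_0\|\xi\|^2,\qquad\xi\in\mathcal E.$$

The proof is in Section 5. We first deduce Proposition 1.2.

By the Lax–Milgram theorem there is a unique $w_k\in\mathcal E_0$ with $\mathcal D(\mathbf k+w_k)\perp\mathcal E_0$. Set

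$$\bar\rho\,\mathsf D(k)=\langle\mathbf k,\mathcal D(\mathbf k+w_k)\rangle=\langle\mathbf k+w_k,\mathcal D(\mathbf k+w_k)\rangle.$$

This is quadratic in $k$. Since $w_k$ has mean zero, $\bar\rho\operatorname{Re}\mathsf D(k)\ge c_0\|\mathbf k\|^2>0$ for $k\ne0$.

Consider the equation

$$(\lambda+iL_\kappa)\psi=\lambda\iota F_1-ij\xi_1,$$

where either $\xi_1=0$, or $\kappa=0$ and $\xi_1=\mathbf k$. Write $\psi=\iota F+\chi$ with $\Theta\chi=0$, and put $\xi=\xi_1+\nabla_\kappa F$. By (2.6), $(\lambda+iL_\kappa)\chi=\lambda\iota(F_1-F)-ij\xi$. Therefore

$$\chi=G_\kappa(\lambda)\big(\lambda\iota(F_1-F)-ij\xi\big). \tag{4.1}$$

Applying $\iota^*$ to the equation for $\chi$, and using (2.6) and (4.1), gives

$$\lambda\rho(F-F_1)+\nabla_\kappa^*\mathcal D_\kappa(\lambda)\xi=-i\lambda\nabla_\kappa^*\,j^*G_\kappa(\lambda)\iota\,(F_1-F). \tag{4.2}$$

By Lemma 4.1(a), $j^*G_\kappa(\lambda)\iota$ stays bounded in the limits below.

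*Proof of Proposition 1.2(a).* Take $F_1=1$, $\xi_1=0$, $\kappa=\eta k$ and $\lambda=\mu\eta^2$. Here $\mu>0$ is fixed and $\eta\downarrow0$. Since $\|\psi\|\le\|\Omega_0\|$, the functions $F$ are bounded in $L^2$. Put $\xi_\eta=\xi/\eta=\nabla F/\eta+O(1)$. Testing (4.2) with $F$ gives

$$\mu\langle F,\rho(F-1)\rangle+\langle\xi_\eta,\mathcal D_\kappa(\lambda)\xi_\eta\rangle=O(\eta)\|\xi_\eta\|. \tag{4.3}$$

By Lemma 4.1(b), $\xi_\eta$ is bounded.

Along a subsequence, $F$ converges weakly to some $F_0$. Since $\nabla F\to0$, ergodicity shows that $F_0$ is constant. Also $\xi_\eta\rightharpoonup w+iF_0\mathbf k$, with $w\in\mathcal E_0$.

Test (4.2) with a fixed function and divide by $\eta$. The limit says $\mathcal D(w+iF_0\mathbf k)\perp\mathcal E_0$, so $w=iF_0w_k$. Next test with $1$ and divide by $\eta^2$. The limit is $\mu(F_0-1)+F_0\mathsf D(k)=0$. Thus

$$F_0=\frac{\mu}{\mu+\mathsf D(k)},$$

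independently of the subsequence.

The real part of (4.3) now gives

$$\mu\langle F,\rho F\rangle+\operatorname{Re}\langle\xi_\eta,\mathcal D\xi_\eta\rangle\to\bar\rho|F_0|^2\big(\mu+\operatorname{Re}\mathsf D(k)\big).$$

Both terms on the left are weakly lower semicontinuous, and the right side is their sum at the weak limits. Hence $F\to F_0$ in norm. By (4.1), $I^*\chi\to0$ for every local $I$. So $I^*\psi\to F_0I^*\Omega_0$ in norm.

To return to the time variable, let $v_\eta(s)=e^{-isL_\kappa/\eta^2}\Omega_0$. Then $\psi=\int_0^\infty\mu e^{-\mu s}v_\eta(s)\,ds$. Exponentials span a dense subspace of $L^1(\mathbb R_+)$, so for every $\theta\in L^1(\mathbb R_+)$,

$$\int\theta(s)\,I^*v_\eta(s)\,ds\to\int\theta(s)e^{-s\mathsf D(k)}ds\;I^*\Omega_0$$

in norm. Moreover,

$$\int_0^\infty\mu e^{-\mu s}\|v_\eta(1+s)-v_\eta(1)\|^2ds=2\bar\rho-2\operatorname{Re}\langle\Omega_0,\psi\rangle\to2\bar\rho\operatorname{Re}\frac{\mathsf D(k)}{\mu+\mathsf D(k)}.$$

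This limit is small for large $\mu$. Hence $I^*v_\eta(1)\to e^{-\mathsf D(k)}I^*\Omega_0$.

Take $IF=F\varphi$, with $\varphi$ in the dense set $\bigcap_mD(N_m^{1/2})$, and put $t=\eta^{-2}$. Since $e^{i\kappa\cdot X}\Omega_0\to\Omega_0$, the claim follows from (2.4). ∎

*Proof of Proposition 1.2(b).* Take $\kappa=0$, $F_1=0$, $\xi_1=\mathbf k$, and let $\lambda\downarrow0$. Testing (4.2) with $F$ shows that $\sqrt\lambda F$ and $\nabla F$ are bounded. Testing with fixed functions shows that $\nabla F\rightharpoonup w_k$. The first test then gives

$$\lambda\langle F,\rho F\rangle+\operatorname{Re}\langle\nabla F-w_k,\mathcal D(\nabla F-w_k)\rangle\to0.$$

So $\sqrt\lambda F\to0$ and $\nabla F\to w_k$ in norm. Since $\Theta\chi=0$, formula (4.1) yields

$$\lambda\|\chi\|^2=\operatorname{Re}\langle\chi,-\lambda\iota F-ij\xi\rangle\to\Delta:=\bar\rho\operatorname{Re}\mathsf D(k).$$

Let $\nu$ be the spectral measure of $L_0$ in the vector $j\mathbf k$. We have shown that

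$$\lambda\|\psi\|^2=\int\frac{\lambda\,d\nu(\omega)}{\lambda^2+\omega^2}\to\Delta.$$

By Karamata's Tauberian theorem for Stieltjes transforms [BGT, §1.7], this is equivalent to $\nu([-\epsilon,\epsilon])\sim2\Delta\epsilon/\pi$ as $\epsilon\downarrow0$. Rescale by $t$, and use $\nu([-\epsilon,\epsilon])\le C\epsilon$ to control the tails. Then

$$\frac1t\Big\|\int_0^te^{-isL_0}j\mathbf k\,ds\Big\|^2=\int\frac{2(1-\cos\omega t)}{t\omega^2}\,d\nu(\omega)\to2\Delta.$$

Differentiating (2.4) at $\kappa=0$ gives

$$\tau^{-t}(k\cdot X)\Omega_0=e^{-itL_0}(k\cdot X)\Omega_0-i\int_0^te^{-isL_0}j\mathbf k\,ds.$$

The first term on the right has constant norm, which proves the claim. ∎

### 4.2 Forward/backward waves

For $R\ge1$, multiply $g$ and $\tilde g$ by $1_{|r|\le R}$. Denote the resulting couplings by $g^R,\tilde g^R$, and the resulting fiber operator by $L_\kappa^R$. Quanta in $r>R$ are forward waves: they will never interact again. Quanta in $r<-R$ are backward waves: they have not yet interacted.

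Put $\Pi=\Gamma(1_{|r|\le R})$. By (3.1), the range of $\Gamma(1_{r\ge-R})$ is invariant under $e^{-itL^R_\kappa}$ for $t\ge0$. Likewise, the range of $\Gamma(1_{r\le R})$ is invariant for $t\le0$. Hence

$$\Pi e^{-itL_\kappa^R}\Pi=e^{-t\mathcal G_\kappa},\qquad t\ge0,$$

is a contraction semigroup on $\Pi\mathcal K$. Write $\mathcal G=\mathcal G_0$. Then $\|\mathcal G_\kappa-\mathcal G\|\le C|\kappa|$. The quantity $2\operatorname{Re}\langle\chi,\mathcal G\chi\rangle\ge0$ is the rate at which $\chi$ emits forward waves.

**Lemma 4.2.** For all sufficiently large $R$, if $\xi\in\mathcal E$, $\chi\in D(\mathcal G)$ and $\|\xi\|^2+\|\chi\|^2=1$, then

$$\|\mathcal G\chi+i\Pi j\xi\|+\|\Theta\chi\|+\operatorname{Re}\langle\chi,\mathcal G\chi\rangle\ge R^{-3}. \tag{4.4}$$

The proof is in Section 6.

## 5 Proof of Lemma 4.1

Let $\Theta^R=\Pi\Theta\Pi$. Suppose that $\|\chi\|=1$ and $\epsilon=\|(\mathcal G+\Theta^R)\chi\|\le1$. Then

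$$\operatorname{Re}\langle\chi,\mathcal G\chi\rangle+\|\Theta\chi\|^2\le\epsilon.$$

So the left side of (4.4), with $\xi=0$, is at most $4\sqrt\epsilon$. Since $\mathcal G+\Theta^R$ is maximal accretive, it is invertible, with

$$\|(\mathcal G+\Theta^R)^{-1}\|\le16R^6. \tag{5.1}$$

We now remove the cutoff. Let $0<\lambda\le1$ and let $I$ be local. By (3.2),

$$\|(N+1)^{1/2}(\lambda+iL_\kappa)^{-1}I\|\le C\lambda^{-2}.$$

As $\Theta$ is local, the resolvent identity gives $\|(N+1)^{1/2}G_\kappa(\lambda)I\|\le C\lambda^{-3}$. Also, each of

$$\|(L_\kappa-L_\kappa^R)(N+1)^{-1/2}\|,\qquad\|(1-\Pi)I\|,\qquad\|\Theta-\Theta^R\|$$

is $O(R^{-m})$ for every $m$.

Compressing the resolvent identity by $\Pi$ shows that, on $\Pi\mathcal K$,

$$\Pi(\lambda+iL^R_\kappa+\Theta^R)^{-1}\Pi=(\lambda+\mathcal G_\kappa+\Theta^R)^{-1}.$$

Put $\mathcal B_R=I_1^*(\mathcal G+\Theta^R)^{-1}\Pi I_2$. When $R^6(\lambda+|\kappa|)$ is small, these facts and (5.1) give

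$$\|I_1^*G_\kappa(\lambda)I_2-\mathcal B_R\|\le C_mR^{-m}\lambda^{-4}+CR^{12}(\lambda+|\kappa|). \tag{5.2}$$

Take $\kappa=0$ and $\lambda=R^{-q}$, with $q$ arbitrarily large. Apply (5.2) to $R$ and to $R'\in[R,2R]$, and sum dyadically. It follows that $\mathcal B_R$ has a limit $\mathcal B$, with $\|\mathcal B_R-\mathcal B\|=O(R^{-m})$ for every $m$. Taking $R=\lambda^{-1/50}$ in (5.2) proves (a).

For (b), let $I_1=I_2=j$. Then $\operatorname{Re}\mathcal D=\operatorname{Re}\mathcal B\ge0$. Given a non-zero $\xi\in\mathcal E$, set

$$\chi=-i(\mathcal G+\Theta^R)^{-1}\Pi j\xi,$$

and normalize so that $\|\xi\|^2+\|\chi\|^2=1$. Then

$$\epsilon:=\operatorname{Re}\langle\xi,\mathcal B_R\xi\rangle=\operatorname{Re}\langle\chi,\mathcal G\chi\rangle+\|\Theta\chi\|^2,\qquad\mathcal G\chi+i\Pi j\xi=-\Theta^R\chi.$$

Lemma 4.2 gives $2\sqrt\epsilon+\epsilon\ge R^{-3}$. Hence $\operatorname{Re}\langle\xi,\mathcal B_R\xi\rangle\ge\frac19R^{-6}\|\xi\|^2$. Fix $R$ so large that $\|\mathcal B_R-\mathcal B\|\le\frac1{18}R^{-6}$. This proves (b). ∎

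## 6 Proof of Lemma 4.2

Suppose that (4.4) fails for a sequence $R\to\infty$, with vectors $\xi,\chi$ depending on $R$. We will extract a stationary state that contradicts Proposition 3.1. In this section $U(t)$ is the group with couplings $g^R,\tilde g^R$, and $L=L_0^R$.

### 6.1 The sequence is almost stationary

Put $\varphi=\Pi j\xi$, so that $\|N_m^{1/2}\varphi\|\le C_m\|\xi\|$. Define

$$u(t)=e^{-itL}\chi-i\int_0^te^{-isL}\varphi\,ds,\qquad u_\pm=u(\pm2R).$$

For $t\ge0$,

$$\Pi u(t)=\chi-\int_0^te^{-s\mathcal G}(\mathcal G\chi+i\varphi)\,ds=\chi+O(tR^{-3}).$$

Also,

$$\frac d{dt}\|u(t)\|^2=2\operatorname{Re}\langle\Pi u(t),-i\varphi\rangle=O\big((1+t)R^{-3}\big).$$

Together these give $\|u(t)-\chi\|^2=O((1+t)^2R^{-3})$. Since $u(-t)-\chi=e^{itL}(\chi-u(t))$, we conclude that

$$\sup_{|t|\le2R}\|u(t)-\chi\|^2\le C/R. \tag{6.1}$$

### 6.2 Forward/backward estimates

If $f$ is supported in $\{\pm r\le R\}$, then $a_x(f^{\pm2R})\chi=0$. By (3.1),

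$$a_0(f)\hat u_\pm=-i\int_0^{\pm2R}U(s)\big[S_0(f^s)\hat u(\pm2R-s)+a_0(f^s)\hat\varphi\big]\,ds. \tag{6.2}$$

Let $b\ge0$ be a one-particle operator supported in $\{\pm r\le R\}$. Sum over a basis, using (2.5), Minkowski's inequality and $\|u(t)\|\le2$. This gives

$$\|d\Gamma(b^2)^{1/2}u_\pm\|\le\int_0^\infty\Big(2\|be^{\mp is\omega}g^R\|+2\|be^{\mp is\omega}\tilde g^R\|+\|d\Gamma(e^{\pm is\omega}b^2e^{\mp is\omega})^{1/2}\varphi\|\Big)ds. \tag{6.3}$$

For $b^2=\langle r\rangle^m1_{\pm r<0}$, the integrand decays rapidly in $s$, uniformly in $R$. Thus

$$\|d\Gamma(\langle r\rangle^m1_{r<0})^{1/2}u_+\|+\|d\Gamma(\langle r\rangle^m1_{r>0})^{1/2}u_-\|\le C_m. \tag{6.4}$$

The backward waves are controlled through $u_+$ and the forward waves through $u_-$. By (6.1), both vectors are close to $\chi$.

### 6.3 The sequence does not vanish locally

**Claim.** There are $c>0$ and a fixed finite-rank projection $\Lambda$ on $\mathcal H$ such that, along a subsequence,

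$$\|\xi\|^2+\|\Lambda\chi\|^2\ge c. \tag{6.5}$$

This is clear unless $\xi\to0$, so assume that $\xi\to0$. Then $\|\chi\|\to1$, and $e^{-isL}\chi-\chi\to0$ for each fixed $s$. We localize in three steps.

*Step 1: the number and the modes of the quanta.* By (6.1) and (6.4), the events $N>N_0$ and "some quantum has $|r|>M$" have small probability in $\chi$, once $N_0$, $M$ and $R$ are large.

Let $q$ be a finite-rank projection in $L^2[-M,M]$. Apply (6.3) to $b=1_{|r|\le M}-q$. The last term contributes $O(\|\xi\|)$. The other terms have a limit as $R\to\infty$, and this limit tends to zero as $q$ increases to $1_{|r|\le M}$, by dominated convergence. We can therefore fix $q$ and $N_0$ so that

$$\limsup\|(1-\Lambda_1)\chi\|\le\tfrac18,\qquad\Lambda_1:=\Gamma(q)\,1(N\le N_0).$$

Duhamel's formula with respect to $e^{-isH_f}$ also gives

$$\|(U(s)-1)\Lambda_1\|\to0\quad\text{as }s\to0,\text{ uniformly in }R. \tag{6.6}$$

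*Step 2: the distance between the two particles.* Consider the test vector

$$\zeta=iH_0P_0\,1(|Y|>K)\,\Lambda_1\hat\chi,\qquad\|\zeta\|_{\mathbb E}\le\|h\|_2.$$

Since $P_0H_0P_0=0$ and $P_0H_0^2P_0=\|h\|_2^2P_0$,

$$\langle\zeta,\dot P_0\hat\chi\rangle_{\mathbb E}=\|h\|_2^2\,\|1(|X|>K)\Lambda_1\chi\|^2. \tag{6.7}$$

Choose a Schwartz function $\vartheta$ with integral $1$ whose Fourier transform is compactly supported and constant near $0$. Put $\vartheta_\eta=\eta^{-1}\vartheta(\cdot/\eta)$. There is $f\in C_c^\infty(\mathbb R_\omega\setminus\{0\})$ with

$$\langle f^s,g\rangle=\vartheta_\eta'(s)-\vartheta'_{1/\eta}(s).$$

Define $A,A'$ by (3.3), with $x=0$ and the present group $U$.

Apply (6.2) to $f^R=1_{|r|\le R}f$ with both signs, subtract, and pair with $\zeta$. The left side is $\langle a_0(f^R)^*\zeta,\hat u_+-\hat u_-\rangle_{\mathbb E}$. It tends to zero by (2.5) and (6.1), because $\zeta$ is supported in $X\in\Sigma$ and $N\le N_0$.

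On the right, the terms containing $\varphi$ are $O(\|\xi\|)$. The overlaps converge in $L^1(ds)$ to those without cutoff. By (6.1) and dominated convergence,

$$\langle\zeta,(A-A')\hat\chi\rangle_{\mathbb E}\to0. \tag{6.8}$$

The vector $\zeta$ is supported in $|Y|>K$. So (2.2) gives $|\langle\zeta,A'\hat\chi\rangle_{\mathbb E}|\le C_\eta/K$. Integration by parts gives

$$\langle\zeta,A\hat\chi\rangle_{\mathbb E}=\int\vartheta_\eta(s)\,\langle U(-s)\zeta,\dot P_0U(-s)\hat\chi\rangle_{\mathbb E}\,ds+O(\eta).$$

As $R\to\infty$, we may replace $U(-s)\hat\chi$ by $\hat\chi$. By (6.6), replacing $U(-s)\zeta$ by $\zeta$ costs an error $\epsilon(\eta)$ that tends to zero with $\eta$, uniformly in $K$. Combining this with (6.7) and (6.8),

$$\limsup\|h\|_2^2\,\|1(|X|>K)\Lambda_1\chi\|^2\le\epsilon(\eta)+C\eta+C_\eta/K.$$

Choose $\eta$ small and then $K$ large. We obtain $\limsup\|1(|X|>K)\Lambda_1\chi\|\le\frac18$.

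*Step 3: the sites of the quanta.* For $f$ in an orthonormal basis of $\operatorname{Ran}q$, stationarity gives

$$\sum_x\|1(|x|>K,\,|x-X|>K)\,a_x(f)u_+\|^2=\|1(|X|>K,\,|Y|>K)\,a_0(f)\hat u_+\|_{\mathbb E}^2.$$

By (6.2) and (2.2), the right side is at most $C(K^{-1}+\|\xi\|)^2$. So, after enlarging $K$, the component of $1(|X|\le K)\Lambda_1\chi$ with a quantum at a site $|x|>2K$ has norm at most $\frac18+o(1)$.

The projection

$$\Lambda=1(|X|\le K)\,\Gamma(1_{|x|\le2K}\otimes q)\,1(N\le N_0)$$

has finite rank on $\mathcal H$, and $\limsup\|(1-\Lambda)\chi\|\le\frac38$. This proves the Claim.

### 6.4 Passage to the limit

Define three random variables, with all norms taken at fixed $\alpha$:

$$\begin{aligned}
\mathsf a&=|\xi|^2+\|\Lambda\chi\|^2,\\
\mathsf e&=\|u_+-\chi\|^2+\|u_--\chi\|^2+\|\Theta\chi\|^2+\int_0^1\|u(t)-\chi\|^2dt,\\
\mathsf b&=|\xi|^2+\|\chi\|^2+R\,\mathsf e+\sum_\pm\|d\Gamma(\langle r\rangle^{m_0}1_{\pm r<0})^{1/2}u_\pm\|^2.
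\end{aligned}$$

By (6.1), (6.4), (6.5) and the failure of (4.4), we have $\mathbb E\mathsf b\le C$ and $\mathbb E\mathsf a\ge c$. Since $\sigma$ preserves $\mathbb P$, there is a set of $\alpha$ of positive measure on which

$$\sum_y\langle y\rangle^{-2d}\,\mathsf b(\sigma_y\alpha)<C'\mathsf a(\alpha), \tag{6.9}$$

with $C'$ independent of $R$. Choose such an $\alpha_R$, outside the null sets on which the earlier identities may fail. Evaluate all fields at $\alpha_R$, and divide them by $\mathsf a(\alpha_R)^{1/2}$.

By (6.9), we may pass to a subsequence with the following properties.

- The potentials converge pointwise to a bounded potential $V_\infty$.
- The fields $\xi_z(\sigma_y\alpha_R)$ converge pointwise to $\Phi(y+z)-\Phi(y)$, where $\Phi(0)=0$ and $|\Phi(y)|\le C\langle y\rangle^{d+1}$.
- The vectors $\hat\chi$, $\hat u_+$ and $\hat u_-$ converge weakly in $\widehat{\mathcal H}^{-d}$ to the same vector $\chi_\infty$. So does $\hat u(t)$, for almost every $t\in[0,1]$.

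Weak lower semicontinuity, applied separately on the two half-lines in $r$, gives $N_{m_0}^{1/2}\chi_\infty\in\widehat{\mathcal H}^{-d}$. Since $\Lambda$ has finite rank,

$$\sum_{z\in\Sigma}|\Phi(z)|^2+\|\Lambda\chi_\infty(0)\|^2=1. \tag{6.10}$$

Let $\mathcal L_\infty$, $U_\infty$ and $\widehat\Omega$ now refer to $V_\infty$, with no cutoff. By the continuity statements in Section 2, we have $\langle\Omega_y,\chi_\infty(y)\rangle=0$ for every $y$. The sources $\hat\varphi$ converge weakly to $[\mathcal L_\infty,\Phi(Y)]\widehat\Omega$. The definition of $u(t)$ therefore passes to the limit:

$$\chi_\infty=U_\infty(t)\chi_\infty-i\int_0^tU_\infty(s)[\mathcal L_\infty,\Phi(Y)]\widehat\Omega\,ds.$$

By Lemma 2.1(b), the last term equals $(U_\infty(t)-1)\Phi(Y)\widehat\Omega$. Thus

$$\psi=\Phi(Y)\widehat\Omega+\chi_\infty$$

is invariant under $U_\infty(t)$ for almost every $t\in[0,1]$, and hence for all $t$. Both $\psi$ and $N_{m_0}^{1/2}\psi$ lie in $\widehat{\mathcal H}^{-p}$.

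Proposition 3.1 gives $\psi\in\mathbb C\widehat\Omega$. Pairing the $y$-th component with $\Omega_y$ shows that $\Phi$ is constant. Hence $\Phi=0$ and $\chi_\infty=0$, which contradicts (6.10). This proves Lemma 4.2 and completes the proof of Theorem 1.1. ∎
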